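\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\title{Low Mach and Knudsen number limit for the Boltzmann equation with large temperature variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
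Slow flows of a dilute gas whose temperature varies at order one obey a Boltzmann equation with two singular scales, one acoustic and one collisional. We construct a symmetrizer and a normal form that are uniform in both. For hard spheres in $\R^3$, they give solutions on a time interval independent of the Mach number and of any smaller Knudsen number, for arbitrarily large temperature variations and ill-prepared data. We then justify the limit. It is the time-dependent ghost effect system when the two numbers are comparable, and the variable-density incompressible Euler system when the Knudsen number is much smaller. For well-prepared data we obtain a first-order rate.
\end{abstract}

\section{Introduction}
\subsection{Presentation of the model}

The Boltzmann equation describes a dilute gas through its phase space density $F(t,x,v)$. When the Mach and Knudsen numbers are small and the temperature is nearly constant, it is approximated by the incompressible Navier--Stokes or Euler equations, see for instance \cite{BGL,DEL,GS,SR,BK}. In many slow flows, however, the temperature is far from constant. Kogan, Galkin and Fridlender \cite{KGF} observed that the thermal stresses, which Navier--Stokes theory neglects, are then as large as the viscous ones. They drive a flow whose speed vanishes with the Knudsen number, and which nevertheless changes the limiting temperature. This is known as the \emph{ghost effect} \cite{Sone}.

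\medskip

We consider hard spheres, with $(x,v)\in\R^3\times\R^3$, on the time scale of the flow:
\begin{equation}\tag{$B$}\label{B}
\partial_tF+\frac1\e v\cdot\nabla F=\frac1{\e^2\nu}Q(F,F).
\end{equation}
The symmetric bilinear operator $Q$ is $Q(f,g)=Q^+(f,g)-\frac12(f\,n[g]+g\,n[f])$, where $n[f](v)=\int|v-v_*|f(v_*)\,dv_*$ and
\[
\int Q^+(f,g)\varphi\,dv=\iiint|v-v_*|f(v_*)g(v)\varphi(v')\,d\sigma\,dv_*\,dv,\qquad v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma .
\]
Here $d\sigma$ is the uniform probability on $\mathbb S^2$. As in \cite{LYY}, we write
\[
F=M+\e G,\qquad M=\frac{\rho}{(2\pi\theta)^{3/2}}\exp\Big(-\frac{|v-\e u|^2}{2\theta}\Big),\qquad \int(1,v,|v|^2)G\,dv=0 .
\]
The quantities involved are
\begin{itemize}
\item $\e$, the Mach number, and $\nu\in(0,1]$, the inverse Reynolds number;
\item $\eta=\e\nu$, the Knudsen number, and $\delta=\e^2\nu$, the collision time;
\item $\rho$, $\e u$ and $\theta$, the density, mean velocity and temperature;
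\item $P=\rho\theta=e^{\e p}$, the pressure.
\end{itemize}
The unknowns $p$, $u$, $G$ and $\theta-1$ will all be of order one.

\subsection{Aims of the paper}

Our goal is to justify the limit $\e\to0$ in \eqref{B}. Formal computations \cite{KGF,DEL,Bob,BLUY} predict the system
\begin{equation}\tag{$GE$}\label{GE}
\left\{\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\qquad \rho\theta=1,\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla\pi=\nu\Div(\mu(\theta)S(u))-\nu^2\Div\Sigma(\theta),\\
&\tfrac52\Div u=\nu\Div(\kappa(\theta)\nabla\theta),
\end{aligned}\right.
\end{equation}
where $S(u)=\nabla u+\nabla u^T-\frac23(\Div u)I$ and the thermal stress has the form
\begin{equation}\label{Sigma}
\Sigma(\theta)=\tau_1(\theta)\big(\nabla^2\theta-\tfrac13\Delta\theta\, I\big)+\tau_2(\theta)\big(\nabla\theta\otimes\nabla\theta-\tfrac13|\nabla\theta|^2I\big).
\end{equation}
For $\nu=0$, this is the incompressible Euler system with variable density.

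\medskip

Between fluid models, such limits are well understood. M\'etivier and Schochet \cite{MS} treated the non-isentropic Euler equations, and Alazard \cite{Al} the full Navier--Stokes equations. Levermore, Sun and Trivisa proved that \eqref{GE} is locally well-posed \cite{LST1} and obtained it from a dispersive Navier--Stokes system \cite{LST2}.

Much less is known at the kinetic level. Huang, Wang, Wang and Yang \cite{HWWY} justified the limit near a one-dimensional diffusion wave of small strength. Esposito, Guo, Marra and Wu \cite{EGMW} solved the stationary problem in a bounded domain, for temperature variations that are independent of $\e$ but small. Both works build solutions around an asymptotic expansion. To our knowledge, the evolution problem with general temperature profiles has remained open. The estimates near local Maxwellians developed for the compressible limit \cite{Caf,GJJ,DL} do not apply, since a unit of time in \eqref{B} contains $1/\e$ acoustic times. We solve this problem locally in time, with no smallness condition on the temperature.

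\medskip

Our starting point is the treatment of pressure and temperature relaxation in a Baer--Nunziato model by Burtea, Crin-Barat and Gonin-{}-Joubert \cite{BCG}. Facing two singular scales, they choose unknowns for which the slow equations contain no singular term, and use a diagonal symmetrizer that preserves the damping. They first estimate the fast variables one derivative below the top order, with a hierarchy of weights. This bound then controls the stiff commutators at top order, and no higher-order expansion is needed.

We carry this scheme over to \eqref{B}, where the fast variable is infinite-dimensional and one of the two scales is oscillatory. The diagonal symmetrizer becomes multiplication by $(M+\delta\jv^{-12})^{-1}$. This weight encodes in a single Hilbert norm the decomposition of Caflisch \cite{Caf}, in the polynomial form of \cite{GMM,DL}. For the sound waves we borrow the powers of the acoustic operator from \cite{MS}, and the $\nu$-weighted norms, the effective velocity and the frequency splitting from \cite{Al}.

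\section{Strategy to reformulate \texorpdfstring{\eqref{B}}{(B)}}
\subsection{Some heuristics}

We regard $M$ as a function of $Z=(\e p,\e u,\theta)$, and set
\[
Z_\infty=(0,0,1),\quad M_\infty=M(Z_\infty),\quad \cD=\partial_t+\e^{-1}v\cdot\nabla,\quad D_t=\partial_t+u\cdot\nabla,\quad Lf=2Q(M,f).
\]
A function is \emph{microscopic} if its moments against $1,v,|v|^2$ vanish, as is the case for every $Q(f,g)$. The kernel of $L$ is the range of $M'(Z)$, and $\bP$ denotes the projection onto it along the microscopic functions. Let
\[
\Pi[f]=\int(v-\e u)\otimes(v-\e u)f\,dv,\qquad q[f]=\frac12\int(v-\e u)|v-\e u|^2f\,dv .
\]
With $\Pi=\Pi[G]$, $q=q[G]$ and $H=\Div q+\e\Pi:\nabla u$, equation \eqref{B} reads
\begin{equation}\label{macro}
\left\{\begin{aligned}
&\e D_tp+\tfrac53\Div u=-\tfrac23H/P,\\
&\e D_tu+\theta\nabla p=-\rho^{-1}\Div\Pi,\\
&D_t\theta+\tfrac23\theta\Div u=-\tfrac23H/\rho,
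\end{aligned}\right.
\end{equation}
\begin{equation}\label{micro}
\delta\cD G=LG+\e Q(G,G)-\nu(\e\partial_tM+v\cdot\nabla M).
\end{equation}
The potential temperature $\vartheta=\theta P^{-2/5}$ is a slow variable, since
\begin{equation}\label{slow}
D_t\vartheta=-\tfrac25\vartheta H/P .
\end{equation}

The usual symmetrizer of $L$ is $1/M$, and it causes two difficulties. First, $\cD\log M$ grows like $|v|^3/\e$, whereas collisions control only one power of $|v|$. Second, for a gas at rest at constant pressure and $h=M\big(a+b\cdot v+c(\frac{|v|^2}{2\theta}-\frac52)\big)\in\ker L$,
\[
\frac1\e\int h^2\,v\cdot\nabla\frac1M\,dv=-\frac5\e\rho\,c\,b\cdot\nabla\theta .
\]
Collisions do not damp this term, and Gronwall's lemma only gives the bound $e^{Ct/\e}$.

\subsection{Strategy}

The first difficulty is removed by modifying $1/M$ at large velocities. The second disappears if $b/\e$ is square integrable in time, which is a dissipation estimate for the rescaled velocity $u$. We therefore work on three levels.
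\begin{enumerate}
\item We estimate $s$ derivatives of $G$, using only the damping in \eqref{micro}.
\item At order $|\alpha|=s+1$ we use the unknown $M'(Z)\partial^\alpha Z+\e\partial^\alpha G$. Unlike $\partial^\alpha F$, its fluid part lies exactly in $\ker L$.
\item We estimate $s$ derivatives of $(p,u)$, after a change of unknowns that removes the singular terms $\Div q/\e$ and $\Div\Pi/\e$ and reveals the viscosity. This change costs derivatives, so we use it only at frequencies below $\delta^{-1/2}$.
\end{enumerate}

\subsection{Symmetrization adapted to the collisions}

Let $Z$ range over a compact set $\mathcal Z\subset\R^4\times(0,\infty)$. Fix $k\ge5$ and put
\[
m=\jv^{-2k},\qquad W=\frac1{M+\delta m}.
\]
We denote by $(\cdot,\cdot)_{(l)}$, $(\cdot,\cdot)_{M,j}$ and $(\cdot,\cdot)_j$ the scalar products of $L^2(dv)$ with weights $\jv^{2l}$, $\jv^{2j}/M$ and $\jv^{2j}W$. The norms are $|\cdot|_{(l)}$, $|\cdot|_{M,j}$ and $|\cdot|_j$, and the first space is $L^2_{(l)}$. Since $M\le Cm$, for all real $j$,
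\begin{equation}\label{comp}
|f|_{(k+j)}\le C|f|_j,\qquad |f|_j\le\min\{|f|_{M,j},\ \delta^{-1/2}|f|_{(k+j)}\}.
\end{equation}

\begin{prop}\label{sym}
For $j\ge0$ and $i\in\mathbb N$, there are $\lambda,C>0$, independent of $Z\in\mathcal Z$ and $\delta\in(0,1]$, such that
\begin{gather}
(Lf,f)_0\le-\lambda|(I-\bP)f|_{1/2}^2+C\delta|f|_0^2,\qquad (Lf,f)_j\le-\lambda|f|_{j+1/2}^2+C|f|_0^2,\label{coer}\\
|Q(f,g)|_{j-1/2}\le C\big(|f|_{1/2}|g|_{j+1/2}+|f|_{j+1/2}|g|_{1/2}\big),\label{bil}\\
|(f,M'(Z)z)_0|\le C\sqrt\delta\,|f|_{-1/2}|z|\quad\text{if $f$ is microscopic},\label{orth}\\
|\partial_ZW|\le C\min\{\jv^2,\delta^{-1/4}\}W,\label{dW}\\
\Big|\int v\,\partial_\theta^iM\,\partial_\theta M\,W\,dv\Big|+\Big|\int v\,(\partial_\theta M)^3W^2\,dv\Big|\le C|\e u|.\label{par}
\end{gather}
\end{prop}

\begin{proof}
Split $f=f_1+f_2$ with $f_1=MWf$ and $f_2=\delta mWf$. As $Wf=f_1/M=f_2/(\delta m)$, we have the identities
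\[
|f|_j^2=|f_1|_{M,j}^2+\delta^{-1}|f_2|_{(k+j)}^2,\qquad (Lf,f)_j=(Lf_1,f_1)_{M,j}+\delta^{-1}(Lf_2,f_2)_{(k+j)} .
\]
On a fixed ball, $|f_2|\le C\delta|f_1|$. Hence \eqref{P3} gives
\[
\delta^{-1}(Lf_2,f_2)_{(k+j)}\le-\lambda\delta^{-1}|f_2|_{(k+j+1/2)}^2+C\delta|f|_0^2 .
\]
Moreover, \eqref{comp} gives $|(I-\bP)f|_{1/2}\le|(I-\bP)f_1|_{M,1/2}+C\delta^{-1/2}|f_2|_{(k+1/2)}$. Together with \eqref{G1}, this proves \eqref{coer}.

For \eqref{bil}, write $Q(f,g)=Q(f_1,g_1)+Q(f_2,g)+Q(f_1,g_2)$. By \eqref{comp}, it suffices to apply \eqref{G2} to the first term and \eqref{P1} to the other two.

Next, $M'(Z)z=M\psi$ where $\psi$ is a combination of $1,v,|v|^2$. If $f$ is microscopic, then $(f,M\psi)_0=-\delta\int f\psi mW\,dv$. The Cauchy--Schwarz inequality and $\delta mW\le1$ give \eqref{orth}.

We have $|\partial_ZW|\le C\jv^2MW^2$ and $MW\le\min\{1,(M/\delta m)^{1/4}\}$, whence \eqref{dW}. Finally, the integrands in \eqref{par} are odd when the mean velocity $\e u$ is zero. Their derivatives with respect to it are bounded by $M$ times a fixed power of $\jv$, because $MW\le1$.
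\end{proof}

The error $C\delta|f|_0^2$ in \eqref{coer} is harmless, since $L$ comes with the factor $1/\delta$.

\subsection{Inversion of the linearized operator}

\begin{lemma}\label{inv}
For $l\ge5$, $L$ is an isomorphism between the microscopic subspaces of $L^2_{(l+1/2)}$ and $L^2_{(l-1/2)}$. Its inverse depends smoothly on $Z$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{sym} with $k=l$ and a small fixed $\delta_0$ in place of $\delta$. The form $-(L\cdot,\cdot)_0$ is then bounded and coercive on the microscopic subspace of $L^2_{(l+1/2)}$. Given a microscopic $f\in L^2_{(l-1/2)}$, the Lax--Milgram lemma yields a unique microscopic $h$ such that $\psi=W(Lh-f)$ is a combination of $1,v,|v|^2$. As $Lh-f$ is microscopic, $\int\psi^2/W=0$, so $Lh=f$. Smoothness follows because the two spaces do not depend on $Z$.
\end{proof}

From now on $k=6$. Let $G_1=L^{-1}(I-\bP)(v\cdot\nabla M)$. It is linear in $\nabla Z$, with coefficients that are smooth functions of $Z$ with values in every $L^2_{(l)}$. The classical Chapman--Enskog computation \cite{BGL} gives
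\[
\Pi[G_1]=-\e\mu(\theta)S(u),\qquad q[G_1]=-\kappa(\theta)\nabla\theta=:-\nabla K(\theta),
\]
where $\mu$ and $\kappa$ are positive multiples of $\sqrt\theta$.

Let $\phi$ be one of the functionals $\Pi[\cdot]$, $q[\cdot]$, $\Pi[\cdot]/\mu(\theta)$. Then $\ell=\phi\circ L^{-1}(I-\bP)$ is bounded on $L^2_{(9/2)}$ and smooth in $Z$. Applying it to \eqref{micro}, we find $\phi(G)=\nu\phi(G_1)+\e\partial_tb+\e r$, where
\begin{equation}\label{br}
b=\eta\,\ell(G),\qquad r=\nu\,\ell(v\cdot\nabla G)-\ell(Q(G,G))-\eta\,(\partial_t\ell)(G).
\end{equation}
With $y=\nu\nabla K(\theta)$, the three choices of $\phi$ give the exact relations
\begin{equation}\label{clos}
\frac\Pi\e=-\nu\mu S(u)+\partial_tb^\Pi+r^\Pi,\qquad q=-y+\e\partial_tb^q+\e r^q,\qquad \frac{\Pi}{\e\mu}=-\nu S(u)+\partial_tb^\mu+r^\mu .
\end{equation}
The thermal stress in \eqref{GE} is defined by
\begin{equation}\label{defSigma}
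\Sigma(\theta)=\ell^\Pi\big(v\cdot\nabla G_1-Q(G_1,G_1)\big)\quad\text{for }Z=(0,0,\theta).
\end{equation}
It has the form \eqref{Sigma} by rotational invariance. The same expression with $\ell^q$ vanishes, because its argument is even in $v$.

\section{Main results}

Fix an integer $s\ge4$ and $A\ge1$. We consider data $F_0=M(Z_0)+\e G_0\ge0$, with $G_0$ microscopic, such that $A^{-1}\le\theta_0\le A$ and
\begin{equation}\label{data}
\|(p_0,u_0,\theta_0-1)\|_{H^s}+\sqrt\nu\|Z_0-Z_\infty\|_{H^{s+1}}+\sum_{|\alpha|\le s+1}\Big\|\frac{\jv^{2s+2}\partial^\alpha G_0}{\sqrt{M(Z_0)}}\Big\|_{L^2_{x,v}}\le A .
\end{equation}
We call such data \emph{admissible}. The derivatives $\partial^\alpha$ always act on $x$.

Let $j_\alpha=2(s+1-|\alpha|)$ and $\|f\|_j^2=\int|f|_j^2\,dx$. We measure a solution by
\begin{gather*}
\cG_n^2=\sum_{|\alpha|\le n}\|\partial^\alpha G\|_{j_\alpha}^2,\qquad (\cG_n^*)^2=\sum_{|\alpha|\le n}\|\partial^\alpha G\|_{j_\alpha+1/2}^2,\\
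X=\|(p,u,\theta-1)\|_{H^s}+\sqrt\nu\|Z-Z_\infty\|_{H^{s+1}}+\sqrt\delta\,\cG_{s+1},\qquad Y=\sqrt\nu\|(p,u)\|_{H^{s+1}}+\cG_{s+1}^* .
\end{gather*}
Let $\mathbb H$ be the space of $f$ with $\partial^\alpha f\in L^2_xL^2_{(6+j_\alpha)}$ for $|\alpha|\le s+1$, and let $\mathbb H_\pm$ be obtained by adding $\pm\frac12$ to the weights. A \emph{solution} of \eqref{B} on $[0,T]$ is required to have its density bounded below and to satisfy
\[
F-M_\infty\in\mathbb X_T:=C([0,T];\mathbb H)\cap L^2(0,T;\mathbb H_+).
\]

\begin{theorem}[Uniform local well-posedness]\label{T1}
There exist $T,\e_0,C>0$, depending only on $s$ and $A$, with the following property. For all $\e\in(0,\e_0]$, $\nu\in(0,1]$ and all admissible data, \eqref{B} has a unique solution on $[0,T]$. It is nonnegative, satisfies $(2A)^{-1}\le\theta\le2A$, and
\[
\sup_{[0,T]}\,(X^2+\cG_s^2)+\int_0^T\big(Y^2+\nu^{-1}\cG_s^2\big)\,dt\le C .
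\]
\end{theorem}

We turn to the limit. A solution $(\bar u,\bar\theta)$ of \eqref{GE} is called \emph{regular} if $\bar\theta>0$, $\nabla\pi\in L^\infty_tL^2$ and
\[
\bar A:=\|(\bar u,\bar\theta-1)\|_{L^\infty_tH^4}+\nu\|\bar\theta-1\|_{L^\infty_tH^5}+\|1/\bar\theta\|_{L^\infty}<\infty ,
\]
where the middle term is omitted if $\nu=0$.

\begin{theorem}[Ghost effect and Euler limits]\label{T2}
Let $T$ be given by Theorem \ref{T1}.

\smallskip\noindent
{\rm(i)} Let $(\e_n,\nu_n)\to(0,\nu)$ with $\nu\in[0,1]$. Consider admissible data such that $(u_0^n,\theta_0^n-1)\to(u_0,\theta_0-1)$ in $L^2$, and assume $\langle x\rangle^3(\theta_0-1)\in H^3$. Then
\[
\theta^n\to\bar\theta\ \text{ in }C([0,T];H^{s-1}_{\rm loc}),\qquad (p^n,u^n)\to(0,\bar u)\ \text{ in }L^2(0,T;H^{s-1}_{\rm loc}),
\]
where $(\bar u,\bar\theta)$ is the unique regular solution of \eqref{GE} with $\bar\theta(0)=\theta_0$ and $\curl(\bar u(0)/\theta_0)=\curl(u_0/\theta_0)$.

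\smallskip\noindent
{\rm(ii)} Let $F$ be a solution given by Theorem \ref{T1}. Let $(\bar u,\bar\theta)$ be a regular solution of \eqref{GE} on $[0,T']\subset[0,T]$, with the same $\nu$. Then
\[
\|(p,u-\bar u,\theta-\bar\theta)\|_{L^\infty(0,T';L^2)}\le C\big(\e+\|(p_0,u_0-\bar u(0))\|_{L^2}+\|\theta_0-\bar\theta(0)\|_{H^1}\big),
\]
where $C$ depends only on $s$, $A$ and $\bar A$.
\end{theorem}

\begin{remark}
In (i), the data need not satisfy the last equation of \eqref{GE}, nor $G_0=\nu G_1$. Both sound waves and a kinetic initial layer are therefore allowed. The simplest example is a local Maxwellian at rest, with uniform pressure and any positive temperature in $1+C_c^\infty(\R^3)$.
\end{remark}

\section{Proof of Theorem \ref{T1}}

Proposition \ref{lwp} gives a local solution for fixed $\e$ and $\nu$. Let $N\ge1$ be chosen later. We work on a subinterval $[0,T_1]$ of $[0,T]$ on which
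\begin{equation}\label{boot}
X\le N,\qquad \|Y\|_{L^2_t}\le N,\qquad \cG_s\le\e^{-1/2},\qquad (2A)^{-1}\le\theta\le2A .
\end{equation}
Constants $C_0,c_0>0$ depend only on $s$ and $A$, while $C_N$ may also depend on $N$. Once $N$ is fixed, $T$ and $\e_0$ are taken so small that each of the finitely many quantities $C_N(\sqrt T+\sqrt\e)$ met below is as small as required. In particular, $Z$ stays in a compact set $\mathcal Z$ depending only on $A$. We use freely the Moser estimates, and the fact that $H^n$ multiplies $H^i$ when $n\ge2$ and $|i|\le n$.

\medskip

If $\phi$ is a bounded functional on $L^2_{(6)}$ depending smoothly on $Z$, then \eqref{comp} gives
\begin{equation}\label{func}
\|\phi(G)\|_{H^s}\le C_N\cG_s,\qquad \|\phi(G)\|_{H^{s+1}}+\|H\|_{H^s}\le C_0\cG_{s+1}+C_N\nu^{-1/2}\cG_s .
\end{equation}
Hence, by \eqref{macro},
\begin{equation}\label{dtZ}
\|\partial_tZ\|_{H^{s-1}}\le C_N(1+\cG_s),\quad \sqrt\delta\|\partial_tZ\|_{H^s}\le C_N,\quad \sqrt\nu\|\partial_tZ\|_{H^s}\le C_N(1+\cG_s+Y).
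\end{equation}
With \eqref{dW}, we deduce
\begin{equation}\label{DW}
|\cD W|\le C_N\e^{-1}\jv\min\{\jv^2,\delta^{-1/4}\}W,\qquad \delta|\cD W|\le C_N\sqrt\e\,\jv W .
\end{equation}

\begin{lemma}\label{comm}
For $|\alpha|\le s+1$, with the convention $\cG_{-1}=0$,
\[
\|[\partial^\alpha,L]G\|_{j_\alpha-1/2}\le C_N(1+\|Z-Z_\infty\|_{H^{|\alpha|}})\cG_{|\alpha|-1},\qquad \|\partial^\alpha Q(G,G)\|_{j_\alpha-1/2}\le C_N\cG_s\cG_{|\alpha|}^* .
\]
\end{lemma}

\begin{proof}
By \eqref{dW}, $|\nabla|f|_j|\le|\nabla f|_j+C_N|f|_{j+2}$. The embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ then give
\[
\sup_x|\partial^\gamma G|_{j_\gamma-4}\le C_N\cG_{|\gamma|+2}.
\]
By \eqref{bil}, we must bound in $L^2_x$ the products of $|\partial^{\alpha-\beta}G|_{j_\alpha+1/2}$ with $|\partial^\beta M|_{j_\alpha+1/2}$, for $\beta\ne0$, or with $|\partial^\beta G|_{1/2}$. If $|\beta|\le2$, we put the factor carrying $\partial^\beta$ in $L^\infty$, which is possible since $s\ge4$. If $|\beta|\ge3$, then $j_\alpha+\frac12\le j_{\alpha-\beta}-4$, so the factor carrying $\partial^{\alpha-\beta}$ is bounded in $L^\infty$ by $C_N\cG_{|\alpha|-1}$.
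\end{proof}

We begin with the fast variable below the top order.

\begin{prop}\label{Pfast}
We have $\cG_s\le C_N$ and $\|\cG_s^*\|_{L^2_t}\le C_N\sqrt\nu\,(\e+\sqrt T)$.
\end{prop}

\begin{proof}
For $|\alpha|=n\le s$, the microscopic function $f=\partial^\alpha G$ solves $\delta\cD f=Lf+R$, where
\[
R=[\partial^\alpha,L]G+\e\partial^\alpha Q(G,G)-\nu\partial^\alpha(\e\partial_tM+v\cdot\nabla M).
\]
Lemma \ref{comm}, \eqref{boot} and \eqref{dtZ} give $\|R\|_{j_\alpha-1/2}\le C_N(\cG_{n-1}+\sqrt\e\,\cG_s^*+\sqrt\nu)$. Multiply by $Wf$ and by $\jv^{2j_\alpha}Wf$. From \eqref{coer} and \eqref{DW} we get
\[
\delta\frac d{dt}\|f\|_0^2+\lambda\|f\|_{1/2}^2\le C_0\|R\|_{-1/2}^2,\qquad
\delta\frac d{dt}\|f\|_{j_\alpha}^2+\lambda\|f\|_{j_\alpha+1/2}^2\le C_0\|R\|_{j_\alpha-1/2}^2+C_0\|f\|_0^2 .
\]
Add a large multiple of the first inequality to the second, and sum over $|\alpha|=n$. This yields a quantity $e_n$, equivalent to $\sum_{|\alpha|=n}\|\partial^\alpha G\|_{j_\alpha}^2$, such that
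\[
\delta e_n'+\sum_{|\alpha|=n}\|\partial^\alpha G\|_{j_\alpha+1/2}^2\le C_N\big(\cG_{n-1}^2+\e(\cG_s^*)^2+\nu\big).
\]
As in \cite{BCG}, we sum over $n$ with weights chosen successively for $n=s,\dots,0$, each large enough to absorb the terms coming from the higher levels. The sum $e$ satisfies $C_N^{-1}\cG_s^2\le e\le C_N\cG_s^2$ and $\delta e'+(\cG_s^*)^2\le C_N\nu$. Both claims follow, since $e(0)\le C_N$ by \eqref{comp} and \eqref{data}.
\end{proof}

\begin{prop}\label{Ptop}
We have
\begin{gather*}
\|(Z-Z_\infty,\vartheta-1)\|_{H^s}+\sqrt\nu\|Z-Z_\infty\|_{H^{s+1}}+\sqrt\delta\,\cG_{s+1}\le C_0,\\
\|\cG_{s+1}^*\|_{L^2_t}+\|H\|_{L^2_tH^s}\le C_0 .
\end{gather*}
\end{prop}

\begin{proof}
Let $|\alpha|=s+1$ and $h=M'(Z)\partial^\alpha Z+\e\partial^\alpha G$. Then $(I-\bP)h=\e\partial^\alpha G$, and $|h|_0$ is equivalent to $|\partial^\alpha Z|+\e|\partial^\alpha G|_0$ by \eqref{comp}. We split
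\[
h=h_1+\e h_2,\qquad h_1=\partial_\theta M\,\partial^\alpha\theta,\qquad h_2=M'(Z)(\partial^\alpha p,\partial^\alpha u,0)+\partial^\alpha G,
\]
so that $\sqrt\nu(\|h\|_0+\|h_1\|_0)\le C_N$ and $\sqrt\nu\|h_2\|_0\le C_0Y$. Differentiating \eqref{B} and using $LM'(Z)=0$, we get
\[
\cD h=\delta^{-1}Lh+R_0+\e^{-1}R_1+\eta^{-1}R_2,
\]
where
\begin{gather*}
R_0=(\partial_tM')\partial^\alpha Z-[\partial^\alpha,M']\partial_tZ,\qquad R_1=(v\cdot\nabla M')\partial^\alpha Z-[\partial^\alpha,M']\,v\cdot\nabla Z,\\
R_2=[\partial^\alpha,L]G+\e\partial^\alpha Q(G,G).
\end{gather*}
Multiplying by $\nu Wh$ and using \eqref{coer}, we obtain
\begin{equation}\label{top}
\frac\nu2\frac d{dt}\|h\|_0^2+\lambda\|\partial^\alpha G\|_{1/2}^2\le C_N+\frac\nu2\iint h^2\cD W+\int\Big(\nu R_0+\frac\nu\e R_1+\frac1\e R_2,h\Big)_0dx .
\end{equation}

\emph{The weight.} We have
\[
\cD W=-\e^{-1}W^2\partial_\theta M\,v\cdot\nabla\theta-W^2M'(Z)\big(\partial_tZ+v\cdot\nabla(p,u,0)\big).
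\]
By Proposition \ref{Pfast} and \eqref{dtZ}, $|\partial_tZ|\le C_N$. Hence \eqref{par} gives $\nu|\iint h_1^2\cD W|\le C_N$. By \eqref{DW},
\[
\nu\e\iint|h_1h_2\cD W|\le C_NY,\qquad \nu\e^2\iint h_2^2|\cD W|\le C_N\sqrt\e\,Y^2 .
\]
Here we used the bound by $\jv^2$ whenever a Gaussian factor is present, and the bound by $\delta^{-1/4}$ for $(\partial^\alpha G)^2$.

\emph{The terms $R_0$ and $R_1$.} Each is a sum of derivatives of $M$ with respect to $Z$, multiplied by a component of $v$ in the case of $R_1$, and applied to at least two derivatives of $Z$ of total order $s+2$. Thus $\sqrt\nu\|R_0\|_0\le C_N(1+Y)$ by \eqref{dtZ}, and $\sqrt\nu\|R_1\|_0\le C_N$. The contributions of $\nu(R_0,h)_0$ and $\nu(R_1,h_2)_0$ are therefore at most $C_N(1+Y)$.

In $(R_1,h_1)_0$, every product containing a derivative of $\e p$ or $\e u$ carries a factor $\e$. The other products contain only derivatives of $\theta$, and their coefficients are $O(\e|u|)$ by \eqref{par}. Consequently
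\[
\frac\nu\e\int|(R_1,h_1)_0|\,dx\le C_N\nu\big(1+\|(p,u,\theta-1)\|_{H^{s+1}}\big)\|\partial^\alpha\theta\|_{L^2}\le C_N(1+Y).
\]

\emph{The term $R_2$.} It is microscopic, so \eqref{orth} gives
\[
\frac1\e\int|(R_2,h)_0|\,dx\le C_0\|R_2\|_{-1/2}\big(\sqrt\nu\|\partial^\alpha Z\|_{L^2}+Y\big).
\]
By Lemma \ref{comm} and Proposition \ref{Pfast}, $\|R_2\|_{-1/2}\le C_N(\nu^{-1/2}\cG_s+\e Y)$, and the $L^2_t$ norm of the right-hand side is at most $C_N(\e+\sqrt T)$.

Integrating \eqref{top}, we conclude that
\[
\sup_t\nu\|h\|_0^2+\int\|\partial^\alpha G\|_{1/2}^2\,dt\le C_0+C_N(\sqrt T+\sqrt\e)\le C_0 .
\]
With Proposition \ref{Pfast} and \eqref{func}, this gives the bounds on $G$ and $H$. Finally, \eqref{slow} yields $\frac d{dt}\|\vartheta-1\|_{H^s}^2\le C_N(1+\|H\|_{H^s})$, so $\|\vartheta-1\|_{H^s}\le C_0$. As $\theta=\vartheta e^{2\e p/5}$ and $\e N\le1$, the bounds on $Z$ follow.
\end{proof}

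It remains to estimate $(p,u)$. Set
\[
I_\infty=\|(p,u)\|_{L^\infty_tH^s},\quad I_p=\sqrt\nu\|p\|_{L^2_tH^{s+1}},\quad I_u=\sqrt\nu\|u\|_{L^2_tH^{s+1}},\quad \Lambda=1+I_\infty+I_p+I_u .
\]
By \eqref{br} and \eqref{dtZ}, $\|r\|_{H^s}\le C_0\nu\cG_{s+1}+C_N\cG_s$. The last two propositions and \eqref{func} thus give, for each of the three pairs $(b,r)$,
\begin{equation}\label{bounds}
\begin{gathered}
\|(\Pi,q,\Pi/\mu)\|_{L^2_tH^{s+1}}\le C_0,\qquad \|b\|_{L^2_tH^{s+1}}\le C_0\eta,\\
\|b\|_{L^\infty_tH^{s+1}}+\|y\|_{L^\infty_tH^s}+\|r\|_{L^2_tH^s}\le C_0\sqrt\nu .
\end{gathered}
\end{equation}
Since $\sqrt\nu\|u\cdot\nabla Z\|_{H^s}\le C_N$, system \eqref{macro} gives
\begin{equation}\label{dt2}
\sqrt\nu\|(\e\partial_tp,\partial_t\theta)\|_{L^2_tH^s}\le C_0(1+I_u),\qquad \sqrt\nu\|\e\partial_tu\|_{L^2_tH^s}\le C_0(1+I_p).
\end{equation}
Let $J$ be the Fourier multiplier $\chi(\sqrt\delta\,\xi)$, where $\chi\in C_c^\infty$ is real, even, and equal to $1$ near $0$. For $i\ge0$,
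\begin{equation}\label{J}
\begin{gathered}
\|Jf\|_{H^{n+i}}\le C_0\delta^{-i/2}\|f\|_{H^n},\qquad \|(1-J)f\|_{H^n}\le C_0\sqrt\delta\|f\|_{H^{n+1}},\\
\|[J,g]f\|_{H^{s-1}}\le C_0\sqrt\delta\|\nabla g\|_{H^{s-1}}\|f\|_{H^{s-1}} .
\end{gathered}
\end{equation}
The last bound follows by writing $J$ as a convolution, since $H^{s-1}$ is an algebra. The next estimates are in the spirit of Kawashima's compensating functions \cite{Ka}.

\begin{prop}\label{Pcomp}
We have $I_p\le C_0(1+I_\infty+I_u)$ and
\[
\nu\|Jy\|_{L^2_tH^{s+1}}^2+\nu\|(1-J)u\|_{L^2_tH^{s+1}}^2\le C_0\Lambda .
\]
\end{prop}

\begin{proof}
The second equation of \eqref{macro} gives
\[
\nu(\theta\nabla p,\nabla p)_{H^s}=-\nu\frac d{dt}(u,\e\nabla p)_{H^s}-\nu(\Div u,\e\partial_tp)_{H^s}-\nu(\e u\cdot\nabla u+\rho^{-1}\Div\Pi,\nabla p)_{H^s}.
\]
The left-hand side is at least $c_0\nu\|p\|_{H^{s+1}}^2-C_N$. Proposition \ref{Ptop}, \eqref{bounds} and \eqref{dt2} yield $I_p^2\le C_0(1+I_\infty+I_u^2+I_p)$, which proves the first claim.

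By the second relation in \eqref{clos},
\[
\nu\|Jy\|_{H^{s+1}}^2=\nu(J(\e r^q-q),Jy)_{H^{s+1}}+\eta\frac d{dt}(b^q,J^2y)_{H^{s+1}}-\eta(b^q,J^2\partial_ty)_{H^{s+1}} .
\]
We integrate in time and use \eqref{bounds} and \eqref{J}. The first term is absorbed, because $\sqrt\nu\|J(\e r^q-q)\|_{L^2_tH^{s+1}}\le C_0$. The boundary terms are at most $C_0\eta\delta^{-1/2}\le C_0$. The last term contributes at most
\[
C_0\eta^2\delta^{-1}\|\partial_ty\|_{L^2_tH^{s-1}}\le C_0\nu\|\partial_t\theta\|_{L^2_tH^s}\le C_0\Lambda .
\]

With $J'=1-J$, the third relation in \eqref{clos} gives
\[
\nu\|S(J'u)\|_{H^s}^2=\Big(J'\Big(r^\mu-\frac\Pi{\e\mu}\Big),S(J'u)\Big)_{H^s}+\frac d{dt}(J'b^\mu,S(J'u))_{H^s}-(J'b^\mu,S(J'\partial_tu))_{H^s}.
\]
The first factor of the first term is at most $C_0\sqrt\nu$ in $L^2_tH^s$. In the other two terms we move the derivative in $S$ onto $b^\mu$. After integration in time, the three terms are bounded by $C_0I_u$, $C_0I_\infty$ and $C_0\eta\|\partial_tu\|_{L^2_tH^s}\le C_0\Lambda$. We conclude with Korn's inequality $\|S(w)\|_{L^2}\ge\|\nabla w\|_{L^2}$.
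\end{proof}

\begin{prop}\label{Pac}
We have $\Lambda\le C_0$.
\end{prop}

\begin{proof}
\emph{Step 1: normal form.} Define $V=(a,w)$ by
\[
a=p+\frac2{3P}\Div b^q,\qquad w=u-\frac2{5P}y+\frac1\rho\Div b^\Pi .
\]
Note that $\|(P^{-1}-1)y\|_{H^s}\le C_N\sqrt\delta$. So \eqref{bounds}, \eqref{J} and Proposition \ref{Pcomp} give
\begin{equation}\label{close}
\|V-(p,u)\|_{L^\infty_tH^s}\le C_0\sqrt\nu,\qquad \sqrt\nu\|J(V-(p,u))\|_{L^2_tH^{s+1}}\le C_0\Lambda^{1/2}.
\end{equation}
Introduce the operators
\[
\cS(a,w)=\big(\tfrac53\Div w,\ \theta\nabla a\big),\qquad \cV=c_1\Delta+c_2\nabla\Div,\qquad c_1=\frac\mu\rho,\quad c_2=\frac\mu{3\rho}+\frac{4\kappa}{15\rho}.
\]
Insert \eqref{clos} in \eqref{macro}, and compute $\partial_ty=\nu\nabla(\kappa\partial_t\theta)$ from the temperature equation. This gives
\begin{equation}\label{nf}
D_tV+\e^{-1}\cS V=(0,\nu\cV u)+f,
\end{equation}
where $f=(f_1,f_2)$ and
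\begin{align*}
f_1={}&\frac5{3\e}\Div\frac{\Div b^\Pi}\rho+\frac23(\partial_tP^{-1})\Div b^q+\frac2{3P}\big(y\cdot\nabla p-\Div r^q-\Pi:\nabla u\big)+u\cdot\nabla(a-p),\\
f_2={}&\frac{2\theta}{3\e}\nabla\frac{\Div b^q}P+(\partial_t\rho^{-1})\Div b^\Pi-\frac{\Div r^\Pi}\rho-\frac25(\partial_tP^{-1})y+u\cdot\nabla(w-u)\\
&+\frac\nu\rho S(u)\nabla\mu+\frac{4\nu}{15P}\nabla(\kappa\theta)\Div u+\frac{2\nu}{5P}\nabla\Big(\kappa\,u\cdot\nabla\theta+\frac{2\kappa}{3\rho}H\Big).
\end{align*}
Term by term,
\[
\|f\|_{H^{s-1}}\le C_0\big(\e^{-1}\|b\|_{H^{s+1}}+\|r\|_{H^s}+\nu\|H\|_{H^s}\big)+C_N(\cG_s+\sqrt\nu),
\]
so that $\|f\|_{L^2_tH^{s-1}}\le C_0\sqrt\nu$.

Let $V^\flat=(a^\flat,w^\flat)=JV$. By \eqref{J}, the commutators $[J,u]\cdot\nabla V$, $\e^{-1}[J,\theta]\nabla a$ and $\nu[J,\cV]u$ are bounded in $H^{s-1}$ by $C_N\sqrt\nu$. We use \eqref{close} to replace $Ju$ by $w^\flat$, and obtain
\begin{equation}\label{low}
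D_tV^\flat+\e^{-1}\cS V^\flat=(0,\nu\cV w^\flat)+f^\flat,\qquad \|f^\flat\|_{L^2_tH^{s-1}}\le C_0\sqrt\nu\,\Lambda^{1/2}.
\end{equation}
Moreover, $\|V^\flat\|_{H^s}\le C_N$ and $\sqrt\nu\|V^\flat\|_{L^2_tH^{s+1}}\le C_0\Lambda$. Below, $\mathcal R$ denotes any quantity bounded by
\[
C_N\big(1+\sqrt\nu\|V^\flat\|_{H^{s+1}}+\|H\|_{H^s}+\nu^{-1/2}\|f^\flat\|_{H^{s-1}}\big).
\]
Its time integral is at most $C_N\sqrt T$.

\emph{Step 2: the sound waves.} The operator $\cS$ is skew-symmetric for
\begin{equation}\label{sp}
\langle(a,w),(a',w')\rangle_\theta=\int\big(\tfrac35aa'+\theta^{-1}w\cdot w'\big)dx .
\end{equation}
It maps $H^{i+1}$ to $H^i$ with norm at most $C_0$, for $-1\le i\le s$. The commutator $[D_t,\cS]$ is of first order, with coefficients bounded by $C_N$ in $H^{s-1}$. Hence $\|[D_t,\cS^s]V^\flat\|_{L^2}\le C_N$.

Each of $\cS^s(a^\flat,0)$ and $\cS^s(0,w^\flat)$ has a single nonzero block, and these blocks are different. Denote the latter by $\cT w^\flat$. Up to a constant, $\cT=B_{s-1}\cdots B_1\Div$, where the $B_i$ are alternately $\theta\nabla$ and $\Div$. With $c=c_1+c_2$, we have $\|\Div\cV w^\flat-c\Delta\Div w^\flat\|_{H^{s-2}}\le C_N$. Each $[B_i,c\Delta]$ is of second order, with coefficients in $H^{s-2}$. It follows that
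\[
\|\cT\cV w^\flat-c\Delta\cT w^\flat\|_{H^{-1}}\le C_N .
\]
We perform the energy estimate on \eqref{low} and on its image by $\cS^s$. The singular terms cancel, and we find
\[
\frac d{dt}\big(\langle V^\flat,V^\flat\rangle_\theta+\langle\cS^sV^\flat,\cS^sV^\flat\rangle_\theta\big)+c_0\nu\|\nabla\cT w^\flat\|_{L^2}^2\le C_0\|f^\flat\|_{H^{s-1}}\|V^\flat\|_{H^{s+1}}+\mathcal R .
\]

\emph{Step 3: the vorticity.} Let $\omega=\curl(w^\flat/\vartheta)$. Divide the second equation of \eqref{low} by $\vartheta$ and take the curl. The singular term becomes
\[
\e^{-1}\curl(e^{2\e p/5}\nabla a^\flat)=\tfrac25e^{2\e p/5}\nabla p\times\nabla a^\flat,
\]
which is bounded by $C_N$ in $H^{s-1}$. Using \eqref{slow} and $\|\vartheta-1\|_{H^{s+1}}\le C_N\nu^{-1/2}$, we get
\[
D_t\omega=\nu c_1\Delta\omega+\curl(f_2^\flat/\vartheta)+g_1+g_2,
\]
with $\|g_1\|_{H^{s-1}}\le C_N(1+\|H\|_{H^s})$ and $\|g_2\|_{H^{s-2}}\le C_N\sqrt\nu$. Here $g_2=\nu\curl(\cV w^\flat/\vartheta)-\nu c_1\Delta\omega$. Since $\|\omega\|_{H^s}\le C_0\|w^\flat\|_{H^{s+1}}+C_N\nu^{-1/2}$, we deduce
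\[
\frac d{dt}\|\omega\|_{H^{s-1}}^2+c_0\nu\|\nabla\omega\|_{H^{s-1}}^2\le C_0\|f^\flat\|_{H^{s-1}}\|V^\flat\|_{H^{s+1}}+\mathcal R .
\]

\emph{Step 4: conclusion.} The principal part of $\cS^sV^\flat$ controls $\nabla^sa^\flat$ and $\nabla^{s-1}\Div w^\flat$ in $L^2$. The rest is at most $C_0\|V^\flat\|_{H^{s-1}}$, by Proposition \ref{Ptop}. Likewise, $\|\curl w^\flat\|_{H^{s-1}}\le C_0(\|\omega\|_{H^{s-1}}+\|w^\flat\|_{H^{s-1}})$. Interpolation, and the same argument with one more derivative, give
\begin{align*}
\|V^\flat\|_{H^s}&\le C_0\big(\|V^\flat\|_{L^2}+\|\cS^sV^\flat\|_{L^2}+\|\omega\|_{H^{s-1}}\big),\\
\|w^\flat\|_{H^{s+1}}&\le C_0\big(\|\nabla\cT w^\flat\|_{L^2}+\|\nabla\omega\|_{H^{s-1}}\big)+C_N\nu^{-1/2}.
\end{align*}
As $\|V^\flat(0)\|_{H^s}\le C_0$, Steps 2 and 3 yield
\[
\|V^\flat\|_{L^\infty_tH^s}^2+\nu\|w^\flat\|_{L^2_tH^{s+1}}^2\le C_0\Lambda^{3/2}.
\]
For the high frequencies, \eqref{J} gives $\|(1-J)(p,u)\|_{H^s}\le C_0\sqrt\nu\|Z-Z_\infty\|_{H^{s+1}}\le C_0$. Combining this with \eqref{close} and Proposition \ref{Pcomp}, we get $I_\infty+I_u\le C_0\Lambda^{3/4}$, and then $\Lambda\le C_0\Lambda^{3/4}$.
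\end{proof}

Propositions \ref{Ptop} and \ref{Pac} show that $\sup X+\|Y\|_{L^2_t}\le C_0$, with $C_0$ independent of $N$. We may assume that $X(0)\le C_0$. We choose $N=2C_0$, and then $T$ and $\e_0$. Since $\cG_s\le C_N$ and $|\theta-\theta_0|\le C_NT$, all the inequalities in \eqref{boot} are strictly improved. By continuity, they hold on $[0,T]$ as long as the solution exists. By \eqref{comp}, they bound the norm of $F-M_\infty$ in $\mathbb X_{T_1}$, and they bound the density from below. Proposition \ref{lwp} therefore extends the solution to $[0,T]$, and Theorem \ref{T1} is proved. \qed

\section{Proof of Theorem \ref{T2}}

Constants are now independent of $\e$ and $\nu$, and we may decrease $\e_0$. Unless another space is named, $O(\e)$ denotes a term of norm at most $C\e$ in $L^2_tL^2$. Evaluating $\mu,\kappa,K$ at $\vartheta$, we set
\[
\mathcal F(u,\vartheta)=\nu\vartheta\Div(\mu S(u))+\tfrac25\nu\sum_i\partial_iK\,\nabla u_i-\nu^2\vartheta\Div\Sigma(\vartheta)-\tfrac4{25}\nu^2\nabla(\kappa\vartheta\Delta K).
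\]
We will use the identity
\begin{equation}\label{DK}
D_t\nabla K(\vartheta)=\nabla(\kappa D_t\vartheta)-\sum_i\partial_iK\,\nabla u_i .
\end{equation}
It shows that, in terms of $\bar w=\bar u-\frac25\nu\nabla K(\bar\theta)$, system \eqref{GE} is equivalent to
\begin{equation}\label{GE2}
\Div\bar w=0,\qquad (\partial_t+\bar u\cdot\nabla)\bar\theta=\tfrac25\nu\bar\theta\Delta K(\bar\theta),\qquad (\partial_t+\bar u\cdot\nabla)\bar w+\bar\theta\nabla\pi=\mathcal F(\bar u,\bar\theta).
\end{equation}

\begin{prop}\label{red}
There is $\tilde V=(\tilde a,\tilde w)$, equal to $(p,u-\frac25\nu\nabla K(\vartheta))$ up to $O(\e)$ in $L^\infty_tH^2$, such that
\begin{equation}\label{reduced}
\left\{\begin{aligned}
&D_t\vartheta=\tfrac25\nu\vartheta\Delta K(\vartheta)+O(\e),\\
&D_t\tilde a+\tfrac5{3\e}\Div\tilde w=\tfrac4{15}\nu\Delta(\kappa(\vartheta)\vartheta\tilde a)-\tfrac23\nu\tilde a\Delta K(\vartheta)+O(\e),\\
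&D_t\tilde w+\tfrac1\e\theta\nabla\tilde a=\mathcal F(u,\vartheta)+O(\e).
\end{aligned}\right.
\end{equation}
\end{prop}

\begin{proof}
Let $\tilde G=G-\nu G_1$, which is microscopic. Applying $\bP$ to \eqref{micro} gives $-\nu\bP(\e\partial_tM+v\cdot\nabla M)=\eta\bP(v\cdot\nabla G)$. Hence
\[
\delta\cD\tilde G=L\tilde G+\e Q(G,G)+\eta\bP(v\cdot\nabla G)-\nu\delta\cD G_1 .
\]
By Theorem \ref{T1} and \eqref{dtZ}, the last three terms are $O(\e)$ in $L^\infty_tH^2_xL^2_{(11/2)}$. We repeat the first energy estimate of Proposition \ref{Pfast} for $|\alpha|\le2$, now with the weight $(M+\delta_0m)^{-1}$, where $\delta_0$ is small and fixed. This gives an energy $e$, equivalent to $\|\tilde G\|^2_{H^2_xL^2_{(6)}}$, with $\delta e'+c_0e\le C\e^2$. Therefore
\[
\tilde G=O(\e)\quad\text{in }L^2_tH^2_xL^2_{(6)} .
\]
In particular, $\Pi$ and $q+y$ are $O(\e)$ in $L^2_tH^2$. Since $Z-(0,0,\vartheta)=O(\e)$ in $L^\infty_tH^4$, equation \eqref{slow} gives the first line of \eqref{reduced}, with an error $O(\e)$ in $L^2_tH^1$.

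Let $\tilde b=\eta\ell(\tilde G)$. It is $O(\e)$ in $L^\infty_tH^3$ and $O(\e^2)$ in $L^2_tH^2$. Also, $\partial_t(b-\tilde b)=\eta\nu\partial_t(\ell(G_1))$ is $O(\e)$ in $L^2_tH^1$. In the formula \eqref{br} for $r$, we replace $G$ by $\nu G_1$ and then $Z$ by $(0,0,\vartheta)$. In view of \eqref{defSigma}, relations \eqref{clos} become
\[
\frac\Pi\e=-\nu\mu(\vartheta)S(u)+\nu^2\Sigma(\vartheta)+\partial_t\tilde b^\Pi+O(\e),\qquad \frac{q+y}\e=\partial_t\tilde b^q+O(\e)\qquad\text{in }L^2_tH^1 .
\]
We insert them in \eqref{macro} and set
\[
\tilde a=p+\tfrac2{3P}\Div\tilde b^q,\qquad \tilde w=u-\tfrac25\nu\nabla K(\vartheta)+\rho^{-1}\Div\tilde b^\Pi .
\]
The second line of \eqref{reduced} then follows from the expansion
\[
P^{-1}\Delta K(\theta)=\Delta K(\vartheta)+\e\big(\tfrac25\Delta(\kappa(\vartheta)\vartheta p)-p\Delta K(\vartheta)\big)+O(\e^2).
\]
The third follows from \eqref{DK} and the first line.
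\end{proof}

\paragraph{Proof of (ii).}
We first control the pressure. Let $\Phi=\mathcal F(\bar u,\bar\theta)-\bar u\cdot\nabla\bar w\in L^\infty_tH^2$. The equation $\Div(\bar\theta\nabla\pi)=\Div\Phi$ gives $\nabla\pi\in L^\infty_tH^2$. Thus $\partial_t\bar\theta\in L^\infty_tH^3$ and $\partial_t(\bar w,\bar u)\in L^\infty_tH^2$, so that $\partial_t\Phi$ and $\nabla\partial_t\pi$ belong to $L^\infty_tL^2$.

Now $\Delta\pi=\Div(\Phi-(\bar\theta-1)\nabla\pi)$. In this vector field and in its time derivative, the terms linear in $(\bar u,\bar\theta-1)$ are derivatives of $L^2$ functions, and the others lie in $L^1\cap L^2$. As $|\xi|^{-1}\in L^2_{\rm loc}(\R^3)$, we may take $\pi\in L^\infty_tH^3$ with $\partial_t\pi\in L^\infty_tL^2$. These bounds depend only on $\bar A$.

Let $\hat\vartheta=\vartheta-\bar\theta$, $\hat a=\tilde a-\e\pi$, $\hat w=\tilde w-\bar w$ and $\hat u=u-\bar u$. For $i=0,1$,
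\[
\|\hat u-\hat w\|_{H^i}\le C(\nu\|\hat\vartheta\|_{H^{i+1}}+\e).
\]
Subtracting \eqref{GE2} from \eqref{reduced}, we get, with $\mu,\kappa,K$ evaluated at $\vartheta$,
\begin{align*}
&D_t\hat\vartheta=\tfrac25\nu\kappa\vartheta\Delta\hat\vartheta-\hat u\cdot\nabla\bar\theta+e_1+O(\e),\\
&D_t\hat a+\tfrac5{3\e}\Div\hat w=\tfrac4{15}\nu\Delta(\kappa\vartheta\hat a)-\tfrac23\nu\hat a\Delta K+O(\e),\\
&D_t\hat w+\tfrac1\e\theta\nabla\hat a=\nu\vartheta\Div(\mu S(\hat w))-\hat u\cdot\nabla\bar w-(\theta-\bar\theta)\nabla\pi+e_2+O(\e),
\end{align*}
where
\[
\|e_1\|_{L^2}\le C\nu\|\hat\vartheta\|_{H^1},\qquad \|e_2\|_{H^{-1}}\le C\nu\big(\|(\hat w,\hat\vartheta)\|_{L^2}+\nu\|\hat\vartheta\|_{H^2}+\e\big).
\]
Put $E_1=\|\hat\vartheta\|_{L^2}^2+\nu^2\|\nabla\hat\vartheta\|_{L^2}^2$ and $E_2=\langle(\hat a,\hat w),(\hat a,\hat w)\rangle_\theta$. We test the three equations with $\hat\vartheta-\nu^2\Delta\hat\vartheta$, $\frac35\hat a$ and $\hat w/\theta$. The singular terms cancel, and the inequalities of Korn and Young give, for some $c>0$,
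\begin{align*}
E_1'+c\nu^3\|\Delta\hat\vartheta\|_{L^2}^2&\le C(E_1+E_2)+\zeta,\\
E_2'+c\nu\|\nabla\hat w\|_{L^2}^2&\le C(E_1+E_2)+C\nu^3\|\Delta\hat\vartheta\|_{L^2}^2+\zeta,
\end{align*}
with $\|\zeta\|_{L^1_t}\le C\e^2$. Adding a large multiple of the first inequality to the second, we obtain (ii) from Gronwall's lemma.

The same computation shows that regular solutions of \eqref{GE} are unique for every $\nu\in[0,1]$. In that case $\hat a$ and the errors are absent, and the gradient of the pressure difference is orthogonal to $\hat w$.

\paragraph{Proof of (i).}
We omit the index on $\e_n$. By Theorem \ref{T1}, \eqref{dtZ} and Ascoli's theorem, along a subsequence, $\theta^n$ and $\vartheta^n$ converge to some $\bar\theta$ in $C([0,T];H^{s-1}_{\rm loc})$, and $u^n$ converges to some $\bar u$ weakly-$*$ in $L^\infty_tH^s$. The limit satisfies $\bar A<\infty$ and the temperature equation in \eqref{GE2}.

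We regard this equation as a linear transport-diffusion equation for $\bar\theta-1$, with coefficients in $L^\infty_tH^4$ up to constants. The weights $\varpi=\langle x\rangle^3\langle x/R\rangle^{-3}$ satisfy $|\partial^\beta\varpi|\le C_\beta\varpi$ uniformly in $R\ge1$. The $H^3$ energy estimate for $\varpi(\bar\theta-1)$ therefore gives, as $R\to\infty$,
\begin{equation}\label{decay}
|\bar\theta-1|+|\nabla\bar\theta|\le C\langle x\rangle^{-3}\quad\text{on }[0,T]\times\R^3 .
\end{equation}

Next we show that the sound waves disperse. This is a variant of the local decay theorem of \cite{MS}, which we prove by a spectral argument of the kind used in \cite{Fe}. By \eqref{reduced}, $\tilde V^n$ is bounded in $L^\infty_tH^2$ and $\e\partial_t\tilde V^n+\cS\tilde V^n=O(\e)$. Fix $\psi=(\psi_0,\psi_1)\in C_c^\infty(\R^3;\R\times\R^3)$ and set
\[
m_n(t)=\int(\tilde a^n\Div\psi_1+\tilde w^n\cdot\nabla\psi_0)(t)\,dx .
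\]
For fixed $t<T$, let $\cS_t$ be the operator $\cS$ with coefficient $\bar\theta(t)$. It is skew-adjoint for the corresponding product \eqref{sp}, denoted by $\langle\cdot,\cdot\rangle$, and $m_n(t')=\langle\tilde V^n(t'),\cS_t\psi\rangle$ for all $t'$. Let $\varphi(\tau)=e^{\tau\cS_t}\cS_t\psi$. For $0\le\tau\le R$, Duhamel's formula gives
\[
|m_n(t+\e\tau)-\langle\tilde V^n(t),\varphi(\tau)\rangle|\le C\sqrt{R\e}+C\int_0^\tau\big\|(\theta^n(t+\e\tau')-\bar\theta(t))\varphi(\tau-\tau')\big\|_{L^2}d\tau' .
\]
The right-hand side tends to $0$ by dominated convergence. Bounding the operator $R^{-1}\int_0^R\varphi(\tau)\otimes\varphi(\tau)\,d\tau$ by its Hilbert--Schmidt norm, we get
\[
\limsup_n\frac1R\int_0^R|m_n(t+\e\tau)|^2d\tau\le C\Big(\frac1{R^2}\iint_{[0,R]^2}|\langle\varphi(\tau),\varphi(\tau')\rangle|^2d\tau\,d\tau'\Big)^{1/2}.
\]
By \eqref{decay} and Lemma \ref{eig}, $\cS_t$ has no nonzero eigenvalue. As $\cS_t\psi$ is orthogonal to $\ker\cS_t$, its spectral measure has no atom. By Wiener's theorem, the last right-hand side tends to $0$ as $R\to\infty$. The $m_n$ are uniformly bounded, so integration in $t$ and Fatou's lemma give $m_n\to0$ in $L^2(0,T)$. Using a countable dense set of $\psi$ and a further subsequence, we conclude that
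\[
(\nabla\tilde a^n,\Div\tilde w^n)(t)\rightharpoonup0\quad\text{for almost every }t .
\]

We now divide the last line of \eqref{reduced} by $\vartheta^n$. Its singular term becomes $\e^{-1}\nabla\tilde a^n+\e^{-1}(e^{2\e p^n/5}-1)\nabla\tilde a^n$, the sum of a gradient and of a term bounded in $L^\infty_tL^2$. Hence $\omega^n=\curl(\tilde w^n/\vartheta^n)$ is bounded in $L^\infty_tH^1\cap H^1_tH^{-1}$. A subsequence converges in $C([0,T];L^2_{\rm loc})$ to some $\omega$, with $\omega(0)=\curl(u_0/\theta_0)$.

For almost every $t$, any weak limit point $(a,w)$ of $\tilde V^n(t)$ in $H^2$ satisfies
\[
a=0,\qquad \Div w=0,\qquad \curl(w/\bar\theta(t))=\omega(t).
\]
These conditions determine $w$, since the difference $z$ of two solutions satisfies $\int|z|^2/\bar\theta=0$. So $\tilde V^n(t)$ converges in $L^2_{\rm loc}$. Interpolation and dominated convergence give $(p^n,u^n)\to(0,\bar u)$ in $L^2_tH^{s-1}_{\rm loc}$.

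We can now pass to the limit in the divided equation, tested against divergence-free fields. If $\mathbb P$ is the Leray projector, the result shows that $\mathbb P(\bar w/\bar\theta)$ is Lipschitz in time with values in $L^2$. The operator $\mathbb P\bar\theta^{-1}$ is invertible on divergence-free fields and Lipschitz in time, so $\partial_t\bar w\in L^\infty_tL^2$. Thus \eqref{GE2} holds with $\nabla\pi\in L^\infty_tL^2$, and the limit is a regular solution. Its initial value is determined by $\theta_0$ and $\omega(0)$. By uniqueness, the whole sequence converges. \qed

\section{Appendix}

\begin{lemma}
For $j\ge0$, uniformly in $Z\in\mathcal Z$,
\begin{gather}
(Lf,f)_{M,0}\le-\lambda|(I-\bP)f|_{M,1/2}^2,\qquad (Lf,f)_{M,j}\le-\lambda|f|_{M,j+1/2}^2+C|f|_{M,0}^2,\label{G1}\\
|Q(f,g)|_{M,j-1/2}\le C\big(|f|_{M,1/2}|g|_{M,j+1/2}+|f|_{M,j+1/2}|g|_{M,1/2}\big).\label{G2}
\end{gather}
\end{lemma}

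\begin{proof}
The first inequality is the classical spectral gap for hard spheres. The second holds because $n[M]\simeq\jv$, while $L+n[M]$ is bounded for each norm $|\cdot|_{M,j}$ by Grad's kernel estimate. See \cite[Chapter 7]{CIP} for both facts. For \eqref{G2}, the Cauchy--Schwarz inequality gives
\[
|Q^+(f,g)|^2\le Q^+(M,M)\,Q^+(f^2/M,g^2/M),\qquad Q^+(M,M)=M\,n[M].
\]
We integrate, using $\langle v'\rangle^{2j}\le C(\jv^{2j}+\langle v_*\rangle^{2j})$. For the loss terms we use $|n[f]|\le C\jv|f|_{M,0}$.
\end{proof}

The next lemma is an $L^2$ version of the Povzner inequality, compare \cite{GMM}.

\begin{lemma}
Let $l\ge5$, and let $F\ge0$ have mass $\rho_F$. Then
\begin{gather}
|Q(f,g)|_{(l-1/2)}\le C\big(|f|_{(3)}|g|_{(l+1/2)}+|f|_{(l+1/2)}|g|_{(3)}\big),\label{P1}\\
2(Q(F,f),f)_{(l)}\le-\big(1-\tfrac4l\big)\rho_F|f|_{(l+1/2)}^2+C|F|_{(l+1/2)}|f|_{(l-1/2)}|f|_{(l+1/2)} .\label{P2}
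\end{gather}
Inequality \eqref{P2} also holds with $2Q^+(F,f)-f\,n[F]$ in place of $2Q(F,f)$. In particular, there is $R$ such that, uniformly in $Z\in\mathcal Z$,
\begin{equation}\label{P3}
(Lf,f)_{(l)}\le-\lambda|f|_{(l+1/2)}^2+C\int_{|v|\le R}f^2\,dv .
\end{equation}
\end{lemma}

\begin{proof}
Let $c=|v'-v_*|/|v-v_*|$. Under $d\sigma$, its law is $2c\,dc$ on $[0,1]$, and $v'-v_*$ makes the angle $\arccos c$ with $v-v_*$. Fix $v_*$ and $c$, and average $\varphi(v')$ over the remaining angle. In polar coordinates centered at $v_*$, this operation is a dilation by $c$ composed with an average over circles of $\mathbb S^2$. Its norm on $L^2(dv)$ is therefore at most $c^{-3/2}$.

In the region $|v_*|\le|v|$, the bound $\langle v'\rangle\le c\jv+2\langle v_*\rangle$ gives
\[
|v-v_*|\langle v'\rangle^{l-1/2}\le c^{l-1/2}\jv^{l+1/2}+C\jv^{l-1/2}\langle v_*\rangle .
\]
In the other region we exchange $v$ and $v_*$. Note that $\int_0^12c^{l-1}dc=2/l$, $\int_0^12c^{-1/2}dc=4$ and $\|\jv f\|_{L^1}\le C|f|_{(3)}$. By duality,
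\begin{align*}
|Q^+(f,g)|_{(l-1/2)}\le{}&\frac2l\big(\|f\|_{L^1}|g|_{(l+1/2)}+\|g\|_{L^1}|f|_{(l+1/2)}\big)\\
&+C\big(|f|_{(3)}|g|_{(l-1/2)}+|g|_{(3)}|f|_{(l-1/2)}\big).
\end{align*}
Since $|n[f]|\le C\jv|f|_{(3)}$ and $n[F]\ge\rho_F\jv-C|F|_{(3)}$, we obtain \eqref{P1} and \eqref{P2}. Splitting $|f|_{(l-1/2)}$ at $|v|=R$ gives \eqref{P3}.
\end{proof}

\begin{prop}\label{lwp}
Fix $\e$ and $\nu$. Let $F_0\in M_\infty+\mathbb H$ be nonnegative, with density bounded below. Then \eqref{B} has a unique local solution. It is nonnegative, and it can be continued as long as its density is bounded below and $\|F-M_\infty\|_{\mathbb X_t}$ stays bounded.
\end{prop}

\begin{proof}
The free transport group is unitary on $\mathbb H$ and $\mathbb H_\pm$, and conjugation by it turns $\cD$ into $\partial_t$. In particular, if $f\in L^2_{t,x}L^2_{(l+1/2)}$ and $\cD f\in L^2_{t,x}L^2_{(l-1/2)}$, then $f\in C_tL^2_xL^2_{(l)}$, and $f$ is absolutely continuous along almost every characteristic. This justifies the kinetic energy identities used in the paper.

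By \eqref{P1} and the Sobolev embedding,
\[
\|Q(f,g)\|_{\mathbb H_-}\le C(\|f\|_{\mathbb H}\|g\|_{\mathbb H_+}+\|f\|_{\mathbb H_+}\|g\|_{\mathbb H}).
\]
Let $g=e^{-t\jv}(F_0-M_\infty)\in\mathbb X_1$. The function $M_\infty+g$ is nonnegative, and its density is bounded below for small times. Write $\|\cdot\|_{(l)}$ for the norm of $L^2_xL^2_{(l)}$, and $l_\alpha=6+j_\alpha$. By \eqref{P2}, \eqref{P1} and Leibniz's rule, as in Lemma \ref{comm},
\[
\int(\partial^\alpha Q(M_\infty+g,f),\partial^\alpha f)_{(l_\alpha)}dx\le-c\|\partial^\alpha f\|_{(l_\alpha+1/2)}^2+C(1+\|g\|_{\mathbb H_+}^2)\|f\|_{\mathbb H}^2 .
\]
The last coefficient is integrable in time. Hence the Galerkin method \cite[Chapter 3]{LM} solves $\delta\cD f-2Q(M_\infty+g,f)=R$ in $\mathbb X_t$, for data in $\mathbb H$ and $R\in L^2_t\mathbb H_-$, with bounds uniform for small $t$.

For $f=F-M_\infty$, equation \eqref{B} is this linear equation with $R=Q(f-g,f-g)-Q(g,g)$. Thus $z=f-g$ must solve $z=z_0+\mathcal B(z,z)$, where $\mathcal B$ is bilinear and bounded on $\mathbb X_t$. Since $z_0(0)=0$, we have $\|z_0\|_{\mathbb X_t}\to0$ as $t\to0$, and the contraction principle gives a solution.

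For any solution, the negative part $F_-$ satisfies
\[
\delta F_-\cD F_-\le\big(2Q^+(F_+,F_-)-F_-n[F_+]+F_-n[F_-]\big)F_- .
\]
The difference $d$ between another solution and a nonnegative solution $F$ satisfies $\delta\cD d=2Q(F,d)+Q(d,d)$. For $f=F_-$ or $f=d$, inequalities \eqref{P1} and \eqref{P2} therefore give
\[
\delta\frac d{dt}\|f\|_{(6)}^2+\big(c-C\sup_x|f|_{(3)}\big)\|f\|_{(13/2)}^2\le C\big(1+\|F-M_\infty\|_{\mathbb H_+}^2\big)\|f\|_{(6)}^2 .
\]
As $\sup_x|f|_{(3)}$ is continuous in time and vanishes initially, Gronwall's lemma and a continuity argument give $f=0$.

Finally, a bound in $\mathbb X_t$ for $t<t_*$ gives $\cD F\in L^2(0,t_*;\mathbb H_-)$. So $F-M_\infty$ has a limit in $\mathbb H$ at $t_*$, from which the solution can be restarted.
\end{proof}

\begin{lemma}[{\cite[Section 5]{MS}}]\label{eig}
Let $\bar\theta\in1+H^4(\R^3)$ be positive, with $|\bar\theta-1|\le C\langle x\rangle^{-1-\gamma}$ and $|\nabla\bar\theta|\le C\langle x\rangle^{-2-\gamma}$ for some $\gamma>0$. For $\lambda>0$, the only solution $a\in H^1(\R^3)$ of $\Div(\bar\theta\nabla a)+\lambda a=0$ is $a=0$.
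\end{lemma}

\end{document}
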